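\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}^3}
\newcommand{\eps}{\varepsilon}
\newcommand{\pos}{\mathsf a}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-unique limits for the harmonic map heat flow]{Non-unique limits for the harmonic map heat flow into analytic targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of L.~Simon, a solution of the harmonic map heat flow from a closed smooth manifold into a closed real-analytic one converges as $t\to\infty$, provided that its gradient stays bounded. We show that this proviso cannot be removed in any dimension $n\ge3$.

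We construct a smooth metric on $\Sp^3$, arbitrarily close to the round one, and a global smooth solution with values in a convex algebraic hypersurface of $\R^4$ which has no limit, even in the sense of distributions. Its limit points are singular harmonic maps whose singularities fill two antipodal circles. The same metric carries non-convergent weak solutions with values in the round $\Sp^2$. For analytic metrics, in contrast, all solutions of the class we consider converge.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\mathcal M,g)$ and $N$ be closed Riemannian manifolds. The harmonic map heat flow
\begin{equation}\label{flow}
\partial_tU=\tau(U),\qquad U:\mathcal M\times[0,\infty)\to N,
\end{equation}
where $\tau$ is the tension field, is the $L^2$-gradient flow of the Dirichlet energy. A global smooth solution approaches a possibly singular harmonic map along suitable sequences of times \cite{St,CS}. This paper addresses the question whether that map can depend on the sequence when $N$ is real-analytic.

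\paragraph{\bf Known results.}
The limit is unique if $N$ is nonpositively curved \cite{Ha}, and it need not be unique for general smooth targets \cite{T1}. \textsc{Simon} \cite{Si} proved uniqueness for analytic $N$ and an arbitrary \emph{smooth} metric $g$, as long as no singularity forms at infinite time.

On surfaces, convergence for analytic targets has been conjectured to persist in the presence of singularities; see the introduction of \cite{Ru}. Results in this direction are due to \textsc{Topping} \cite{T1,T2}, \textsc{Waldron} \cite{Wa} and \textsc{Rupflin} \cite{Ru}, and the related finite-time problem is studied in \cite{RWW}. In dimension $n\ge3$, \textsc{Huang \& Wang} \cite{HW} obtained a unique limit for homogeneous targets, under a smallness condition which forces the limit to be smooth. To our knowledge, the case of singular limits has remained open.

\paragraph{\bf Main results.}
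We settle this case in the negative, and we identify the source of the failure.
\begin{itemize}
\item In every dimension $n\ge3$ there is a global \emph{smooth} solution of \eqref{flow} into a closed analytic target which has no weak limit (Theorem~\ref{thm1}).
\item The target can be the round $\Sp^2$, if smooth solutions are replaced by weak solutions obtained from Minimizing Movements (Theorem~\ref{thm2}).
\item In the same range of energies and symmetries, all solutions converge if the \emph{domain} metric is analytic as well (Theorem~\ref{thm3}).
\end{itemize}
Thus the analyticity of $g$, which plays no role in Simon's theorem, becomes decisive once point singularities are present. We make no claim about surfaces, or about analytic domain metrics at higher energies.

\paragraph{\bf The reduced energy.}
A point singularity can move, and its energy depends on the metric around its position. We consider odd maps on $\Sp^3$ and construct, for each $a\in\Sp^3$, a weakly harmonic map $w_a$ with singularities at $\pm a$. Its energy $f(a)$ is the \emph{reduced energy}. The proof rests on two facts. First, $f$ can be \emph{any} smooth even function close to $4\pi^2$, for a suitable conformal metric (Proposition~\ref{inverse}). Second, the $L^2$-norm of the tension of a low-energy map controls, linearly, both its distance from some $w_a$ and $|\nabla f(a)|$ (Proposition~\ref{key}).

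We then let $f$ be a valley spiralling towards a circle, as in the classical finite-dimensional example \cite{PdM}. Maps with fixed singularities and their deformations have been studied in \cite{HM,GL}. Comparison with a finite-dimensional family of singular models is the strategy of \cite{MRS,Ru} on surfaces. To treat smooth and weak flows together, we use the generalized solutions of \textsc{Rossi, Segatti \& Stefanelli} \cite{RSS}, in which the energy is an independent variable.

\paragraph{\bf Plan of the paper.}
Section~\ref{s2} fixes the setting and the solution notions, and Section~\ref{s3} states the theorems. The reduced energy is studied in Section~\ref{s4} and the tension estimate in Section~\ref{s5}. The theorems are proved in Section~\ref{s6}. The Appendix contains the blow-up analysis.

\section{Solution notions}\label{s2}

\subsection{Problem setup}

\paragraph{\bf The domain.}
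We view $\Sp^3$ as the group of unit quaternions, with round metric $g_0$, and put $\RP=\Sp^3/\{\pm1\}$. For a smooth even function $\sigma$ with $\|\sigma\|_{C^4}\le1$, let
\[
g_\sigma=e^{2\sigma}g_0,\qquad E_\sigma(U)=\frac12\int_{\Sp^3}e^\sigma|\nabla U|^2\,dx .
\]
This is the Dirichlet energy of $g_\sigma$. The symbols $\|\cdot\|$ and $\tau$ denote the $L^2$-norm and the tension field of $g_\sigma$. Balls and all other norms are round, unless stated otherwise. \emph{All maps from $\Sp^3$ into the target are odd}: $U(-x)=-U(x)$. In particular they have zero mean.

The \emph{cylindrical coordinates} about $a\in\Sp^3$ are given by
\[
x=a(\tanh s+\omega\sech s),\qquad (s,\omega)\in\R\times\Sp^2,
\]
where $\Sp^2$ is the sphere of imaginary unit quaternions. Here $g_0=\sech^2s\,(ds^2+d\omega^2)$ and $\sech s=\sin\dist(x,a)$. The antipodal map is $(s,\omega)\mapsto(-s,-\omega)$. The \emph{hedgehog} $u_a(x)=\omega$ has energy $E_0(u_a)=4\pi^2$.

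\paragraph{\bf The target.}
For an integer $m\ge4$, let
\[
N=N_m=\{(v,h)\in\R^3\times\R:\ |v|^2+P(h)=1\},\qquad P(h)=\Big(\frac h{2m}\Big)^{2m}.
\]
This closed, convex, analytic hypersurface contains the round $\Sp^2=N\cap\{h=0\}$ as a totally geodesic submanifold. For $U=(v,h)$, with gradients taken in $g_\sigma$,
\begin{equation}\label{tension}
\tau(U)=\Delta_{g_\sigma}U+\Lambda\,\big(v,\tfrac12P'(h)\big),\qquad
\Lambda=\frac{|\nabla v|^2+\frac12P''(h)|\nabla h|^2}{|v|^2+\frac14P'(h)^2}.
\end{equation}
On $N$ we have $P\le(h/2m)^2$ and $|P'|,P''\le1$, and the denominator of $\Lambda$ is at least $1/4$. Hence the principal curvatures of $N$ lie in $[0,2]$ for every $m$.

\subsection{Generalized solutions}
Let the target be $N$ or $\Sp^2$. We regard $E_\sigma$ as a functional on the odd $L^2$-maps into the target, equal to $+\infty$ outside $H^1$. Its sublevels are compact. The local slope and, for $\varphi\ge E_\sigma(U)$, the relaxed slope are
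\begin{gather*}
|\partial E_\sigma|(U)=\limsup_{V\to U}\frac{(E_\sigma(U)-E_\sigma(V))^+}{\|U-V\|},\\
|\partial^-E_\sigma|(U,\varphi)=\inf\Big\{\liminf_j|\partial E_\sigma|(U_j):\ U_j\to U\text{ in }L^2,\ E_\sigma(U_j)\to\varphi\Big\}.
\end{gather*}

\begin{definition}[{\cite[Sec.~2.3]{RSS}}]
A \emph{generalized solution} on $[0,T)$ is a pair $(U,\varphi)$, with $U\in H^1_{\rm loc}([0,T);L^2)$ and $E_\sigma(U(t))\le\varphi(t)<\infty$, such that $D(t):=|\partial^-E_\sigma|(U(t),\varphi(t))$ satisfies
\begin{equation}\label{edi}
\frac12\int_{t'}^{t''}\big(\|\partial_tU\|^2+D^2\big)\,dt\le\varphi(t')-\varphi(t'')\qquad\text{for all }0\le t'\le t''<T.
\end{equation}
\end{definition}

\paragraph{\bf Smooth solutions.}
If $U$ is smooth, the normal component of $V-U$ is $O(|V-U|^2)$. Hence
\[
E_\sigma(V)\ge E_\sigma(U)-\|\tau(U)\|\,\|V-U\|-C_U\|V-U\|^2,
\]
and $|\partial E_\sigma|(U)\le\|\tau(U)\|$. So a smooth odd solution of \eqref{flow}, with $\varphi=E_\sigma(U)$, is a generalized solution.

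\paragraph{\bf Minimizing Movements.}
The implicit Euler scheme is built on the problem
\begin{equation}\label{prox}
\text{minimize}\quad V\mapsto E_\sigma(V)+\frac\kappa2\|V-U\|^2\quad\text{among odd maps into the target},
\end{equation}
with time step $1/\kappa$. Since the sublevels are compact, the scheme has limit curves from every datum of finite energy. Each of them is the first component of a generalized solution on $[0,\infty)$ with $\varphi(0)=E_\sigma(U(0))$; see \cite[Sec.~4.1]{RSS} and \cite[Cor.~3.3.4]{AGS}. For the target $\Sp^2$ these curves are weak solutions of \eqref{flow}, since the discrete equation passes to the limit in the form $\dive(e^\sigma U\times\nabla U)=e^{3\sigma}U\times\partial_tU$, as in \cite{BCGS}.

\section{Main results}\label{s3}

Let $K$ be an embedded circle in an open hemisphere of $\Sp^3$. We say that a curve $U$ \emph{wanders along $K$} if the following two properties hold.
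\begin{itemize}
\item[(W1)] Every sequence $t_j\to\infty$ has a subsequence along which $U(t_j)$ converges strongly in $H^1$. The limit is $\Sp^2$-valued, minimizes $E_\sigma$ among odd maps, and has singular set $\{a,-a\}$ for some $a\in K$.
\item[(W2)] Every $a\in K$ occurs in this way.
\end{itemize}
Such a curve has no limit in the sense of distributions, not even modulo isometries of the target.

\begin{theorem}[A smooth solution without limit]\label{thm1}
Let $m$ be sufficiently large. There are a circle $K$, smooth even functions $\sigma$ arbitrarily close to $0$ in $C^\infty$, and for each of them a smooth solution $U:(\Sp^3,g_\sigma)\times[0,\infty)\to N_m$ of \eqref{flow} which wanders along $K$.
\end{theorem}

Taking the product of the domain with a flat torus, and extending $U$ constantly, gives a smooth solution without weak limit in every dimension $n\ge3$.

\begin{theorem}[The round target]\label{thm2}
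For the same $\sigma$ and $K$, there is a non-empty $H^1$-open set of odd maps $U_0:\Sp^3\to\Sp^2$ such that every global generalized solution starting from $(U_0,E_\sigma(U_0))$ wanders along $K$.
\end{theorem}

\begin{theorem}[Analytic metrics]\label{thm3}
There is $\delta>0$ with the following property. Let $\sigma$ be even and real-analytic with $\|\sigma\|_{C^4}\le\delta$, and let the target be $\Sp^2$, or $N_m$ with $m$ sufficiently large. Then for every global generalized solution with $\varphi(0)<4\pi^2+\delta$, the maps $U(t)$ converge strongly in $H^1$ as $t\to\infty$.
\end{theorem}

\section{The reduced energy}\label{s4}

\subsection{Harmonic maps with pinned singularities}
In this subsection we use cylindrical coordinates about $1$ and the product metric on $\R\times\Sp^2$.

\begin{lemma}\label{pinned}
For even $\sigma$ near $0$ in $C^4(\Sp^3)$, there is an odd weakly harmonic map $w_\sigma:(\Sp^3,g_\sigma)\to\Sp^2$ such that $w_0=\omega$ and $\sigma\mapsto w_\sigma\in C^3_b(\R\times\Sp^2)$ is analytic.
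\end{lemma}

\begin{proof}
Let $X^j$ be the space of odd fields $V$ with $V\cdot\omega=0$ and $\cosh(s/2)V\in H^j(\R\times\Sp^2)$. For $b\in\R^3$, let $Y_b=b-(b\cdot\omega)\omega$, and let $\mathsf m_b$ be the time-one flow of this conformal field. We look for the odd map
\[
w=\mathsf m_{b\tanh s}\Big(\frac{\omega+V}{|\omega+V|}\Big),\qquad V\in X^5,\ b\in\R^3,
\]
and for a multiplier $\gamma\in\R^3$, such that
\begin{equation}\label{pin}
\Delta w+|\nabla w|^2w+(\nabla\sigma-\tanh s\,\partial_s)\cdot\nabla w-\sech s\;\gamma\times w=0 .
\end{equation}
The left-hand side is orthogonal to $w$, so it suffices to annihilate its projection onto $\omega^\perp$. M\"obius maps of $\Sp^2$ are harmonic, and the derivatives of $\sigma$ of orders $1$ to $4$ are $O(e^{-|s|})$. Hence this projection is an analytic function of $(\sigma,V,b,\gamma)$ with values in $X^3$. Its differential at the origin in the last three variables is
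\begin{equation}\label{lin}
(V,b,\gamma)\mapsto(\partial_s^2-\tanh s\,\partial_s-J)(V+\tanh s\,Y_b)-\sech s\;\gamma\times\omega .
\end{equation}
Here $J$ is the Jacobi operator of the identity of $\Sp^2$, namely the Hodge Laplacian minus $2$. Its kernel consists of the fields $Y_e$ and $e\times\omega$, $e\in\R^3$, and $J\ge4$ on the orthogonal complement. We check that \eqref{lin} is an isomorphism.

On $(\ker J)^\perp$, conjugate by $\cosh(s/2)$ and put $p=\frac12\tanh(s/2)$. The negative of the resulting operator has the quadratic form
\[
\int|\partial_sW|^2+JW\cdot W-\big(\tfrac12\sech^2s+p^2+p\tanh s\big)|W|^2 .
\]
This is coercive, so the Lax--Milgram lemma and elliptic regularity apply.

On $\ker J$ we must solve $(\sech s\,y')'=\sech s\,F$. A solution with $y'$ in the weighted space exists if and only if $\int_\R\sech s\,F=0$, and then
\[
y'(s)=-\cosh s\int_s^\infty\sech s'\,F(s')\,ds'.
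\]
Young's inequality bounds $y'$, and $y-y(\pm\infty)$ on $\pm s>0$, in the weighted norms. For the components along $Y_e$, both $F$ and $y$ are odd. The condition is then automatic, and $y(\infty)$ determines $b$. For the components along $e\times\omega$, both are even. The condition then determines $\gamma$, and the additive constant is fixed by $y(\pm\infty)=0$.

The analytic implicit function theorem now solves \eqref{pin}. Multiplying \eqref{pin} by $e^\sigma\sech s\;\gamma\times w$ and integrating by parts gives $\int e^\sigma\sech^2s\,|\gamma\times w|^2=0$. Thus $\gamma=0$, and $w$ is harmonic off $\pm1$. It has finite energy and points have zero capacity, so it is weakly harmonic on $\Sp^3$.
\end{proof}

Write $\sigma^a(x)=\sigma(ax)$ and define
\[
F(\sigma)=E_\sigma(w_\sigma),\qquad w_{\sigma,a}(x)=w_{\sigma^a}(a^{-1}x),\qquad f_\sigma(a)=F(\sigma^a)=E_\sigma(w_{\sigma,a}).
\]
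The \emph{reduced energy} $f_\sigma$ is even. For smooth small $\sigma$, the singular set of $w_{\sigma,a}$ is exactly $\{a,-a\}$. Since $w_\sigma$ is harmonic,
\begin{equation}\label{DF}
DF(\sigma)[\psi]=\int_{\Sp^3}\psi\,k_\sigma\,dx,\qquad k_\sigma=\tfrac12e^\sigma|\nabla w_\sigma|^2,
\end{equation}
where the gradient is again round.

\subsection{Prescribing the reduced energy}
Let $r=\dist(x,\pm1)$, and let $\mathcal K$ be the space of kernels with finite norm $\sum_{j\le2}\sup r^{2+j}|\nabla^jk|$. By Lemma~\ref{pinned}, $F$ and $\sigma\mapsto k_\sigma\in\mathcal K$ extend to bounded holomorphic maps on a complex ball of even $C^4$ functions.

Put $T_k\psi(a)=\int\psi(ax)k(x)\,dx$. This operator commutes with left translations and preserves the space $\mathcal H_l$ of spherical harmonics of degree $l$. Split $k=\sum_{j\ge0}k^{(j)}$ dyadically in $r$. For $\|k\|_{\mathcal K}\le1$,
\[
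\|k^{(j)}\|_{L^1}\le C2^{-j},\qquad \|(1-\Delta)k^{(j)}\|_{L^1}\le C2^{j}.
\]
As $1-\Delta=(l+1)^2$ on $\mathcal H_l$, the $L^2$-norm of $T_k$ on $\mathcal H_l$ is at most $C\sum_j\min\{2^{-j},2^j(l+1)^{-2}\}\le C/(l+1)$. Therefore
\begin{equation}\label{gain}
\|T_k\psi\|_{H^1}\le C\|k\|_{\mathcal K}\|\psi\|_{L^2}.
\end{equation}
For $k_0=1/\sin^2r$ and even $l$, the Funk--Hecke formula gives
\begin{equation}\label{FH}
T_{k_0}|_{\mathcal H_l}=4\pi\int_0^\pi\frac{\sin(l+1)r}{(l+1)\sin r}\,dr=\frac{4\pi^2}{l+1}.
\end{equation}

\begin{proposition}\label{inverse}
Let $f_1$ be smooth and even. For small $\eps$ there is a smooth even $\sigma_\eps$ with $f_{\sigma_\eps}=4\pi^2+\eps f_1$. Moreover $\sigma_\eps\to0$ in $C^\infty$, and $\sigma_\eps=\eps T_{k_0}^{-1}f_1+O(\eps^2)$ in $C^4$.
\end{proposition}

\begin{proof}
We first show that $\Phi:\sigma\mapsto f_\sigma$ maps a small complex ball of $H^{14}_{\rm even}$ into a bounded subset of $H^{15}_{\rm even}$. By weak lower semicontinuity we may take $\sigma$ smooth. Let $X^\alpha$ be a word of length $1\le|\alpha|\le15$ in three fields generating the left translations. Then $X^\alpha f_\sigma(a)$ is a sum of terms
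\[
D^pF(\sigma^a)\big[(X^{\alpha_1}\sigma)^a,\dots,(X^{\alpha_p}\sigma)^a\big],\qquad \textstyle\sum_i|\alpha_i|=|\alpha|.
\]
By symmetry, we may assume that $\alpha_1$ is the longest word. The others have length at most $7$, so the corresponding entries are bounded in $C^4$.

If $|\alpha_1|\le14$, differentiating \eqref{DF} bounds the term by $C\int|X^{\alpha_1}\sigma|(ax)\,r^{-2}dx$. This is bounded in $L^2(da)$ by Minkowski's inequality.

If $|\alpha_1|=15$, then $p=1$, and the term is $G(a,a)$, where $G(a,b)=(T_{k_{\sigma^b}}X^\alpha\sigma)(a)$. The map $b\mapsto k_{\sigma^b}$ is bounded in $C^2(\Sp^3;\mathcal K)$. Moving one field $X$ outside $T$ and using \eqref{gain} bounds $G$ and its first two $b$-derivatives in $L^2(da)$, uniformly in $b$. By the embedding $H^2\subset L^\infty$ in the variable $b$, the function $\sup_b|G(\cdot,b)|$ is bounded in $L^2$.

Thus $\Phi$ is bounded. It is holomorphic because each $\sigma\mapsto f_\sigma(a)$ is. By \eqref{FH}, $D\Phi(0)=T_{k_0}$ is an isomorphism, so $\Phi$ has an analytic local inverse $\Psi$, which preserves real functions. Set $\sigma_\eps=\Psi(4\pi^2+\eps f_1)$.

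For the regularity we use the equivariance argument of \cite{EM}. Like $\Phi$, the map $\Psi$ commutes with left translations. Hence $b\mapsto\sigma_\eps^b=\Psi(4\pi^2+\eps f_1^b)$ is smooth into $H^{14}$, and each of its derivatives is $O(\eps)$.
\end{proof}

\section{A tension estimate near the hedgehogs}\label{s5}

\subsection{Admissible maps}
Put $\Theta(x,r)=\frac1{2r}\int_{B_r(x)}e^\sigma|\nabla U|^2$. We call an odd map $U\in H^1(\Sp^3;N)$ \emph{admissible} if
\begin{itemize}
\item \eqref{tension} holds weakly, with a tangent field $\tau(U)\in L^2$;
\item for every smooth vector field $X$, with flow $\Phi_t$,
\begin{equation}\label{stat}
\frac d{dt}\Big|_{t=0}E_\sigma(U\circ\Phi_t^{-1})=\int\tau(U)\cdot XU\;e^{3\sigma}dx;
\end{equation}
\item $U$ is of class $W^{2,2}$ near every point $x$ with $\liminf_{r\to0}\Theta(x,r)<1$.
\end{itemize}
Smooth maps are admissible. So is every solution $V$ of \eqref{prox} with $\kappa\ge0$, for either target, and $\|\tau(V)\|\le\kappa\|V-U\|$.

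Indeed, a variation in a small ball can be extended by oddness, which gives the first two properties. It also shows that $V$ minimizes the energy in small balls $B_r$ up to an error $Cr^3$. By \cite{SU,Lu}, such a map is continuous, and hence $W^{2,2}$, off a finite set. At each point of this set its rescalings subconverge strongly in $H^1$ to the homogeneous extension of a non-constant harmonic sphere. Since the sectional curvature of $N$ is at most $4$, the Gauss--Bonnet formula shows that this sphere has energy at least $\pi$. Thus the density there is at least $\pi/e>1$.

\begin{proposition}\label{key}
There are $\delta,m_0,C>0$ with the following property. If $\|\sigma\|_{C^4}\le\delta$, $m\ge m_0$, and $U$ is admissible with $E_\sigma(U)\le4\pi^2+\delta$, then there are $a\in\Sp^3$ and $Q\in O(3)$ such that
\begin{equation}\label{keyest}
\|U-(Qw_{\sigma,a},0)\|_{H^1}+|E_\sigma(U)-f_\sigma(a)|^{1/2}+|\nabla f_\sigma(a)|\le C\|\tau(U)\|.
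\end{equation}
\end{proposition}

\begin{corollary}\label{cor}
Let $\sigma$ and $m$ be as above, and let the target be $N$ or $\Sp^2$. If $E_\sigma(U)\le\varphi<4\pi^2+\delta$, then \eqref{keyest} holds for some $a,Q$ with $\varphi$ in place of $E_\sigma(U)$ and $2|\partial^-E_\sigma|(U,\varphi)$ in place of $\|\tau(U)\|$.
\end{corollary}

\begin{proof}
Suppose that $U$ has finite local slope, and let $V_\kappa$ solve \eqref{prox}. As $\kappa\to\infty$, we have $V_\kappa\to U$ in $L^2$ and $E_\sigma(V_\kappa)\to E_\sigma(U)$. Moreover,
\[
\tfrac\kappa2\|V_\kappa-U\|^2\le E_\sigma(U)-E_\sigma(V_\kappa)\le\big(|\partial E_\sigma|(U)+o(1)\big)\|V_\kappa-U\| .
\]
Hence $\|\tau(V_\kappa)\|\le2|\partial E_\sigma|(U)+o(1)$. Since $(a,Q)$ ranges in a compact set, \eqref{keyest} passes to the limit, first as $\kappa\to\infty$ and then along the sequences defining the relaxed slope.
\end{proof}

\subsection{The structure of low-energy maps}

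\begin{lemma}\label{ground}
Let $m_j\to\infty$ and $\sigma_j\to0$ in $C^4$. If $U_j\in H^1(\Sp^3;N_{m_j})$ are odd and $\limsup E_{\sigma_j}(U_j)\le4\pi^2$, then a subsequence converges strongly in $H^1$ to $(Qu_a,0)$ for some $a$ and $Q\in O(3)$.
\end{lemma}

\begin{proof}
Let $v$ minimize $E_0$ among odd maps into $\Sp^2$. By the Borsuk--Ulam theorem, $v$ has a singular point $a$. In cylindrical coordinates about $a$, put
\[
H(s)=\frac12\int_{\Sp^2}\big(|\nabla_\omega v|^2-|\partial_sv|^2\big).
\]
Identity \eqref{stat} with $X=\zeta(s)\partial_s$ gives $H'=-\tanh s\int_{\Sp^2}|\partial_sv|^2$. The limits $H(\pm\infty)$ equal the energy of a non-constant harmonic map $\Sp^2\to\Sp^2$. Hence $H\ge4\pi$ everywhere, and
\[
E_0(v)=\int_\R\sech s\,\Big(H+\int_{\Sp^2}|\partial_sv|^2\Big)ds\ge4\pi^2 .
\]
Equality must hold, because $u_a$ is a competitor. So $v$ is a conformal or anticonformal diffeomorphism in $\omega$, independent of $s$. Being odd, it is orthogonal. The minimizers are therefore exactly the maps $Qu_a$.

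Now $h_j$ is bounded in $L^2$, so $1-|v_j|^2\le(h_j/2m_j)^2\to0$ in $L^1$. A weak limit of $v_j$ is thus one of these minimizers. The energy bound gives strong convergence and $\nabla h_j\to0$.
\end{proof}

For admissible maps with $E_\sigma(U)\le50$ and $\|\tau(U)\|\le1$, there are universal constants $\eps_0\in(0,\frac14)$, $r_0$ and $C$ such that, with $\rho=\dist(x,\cdot)$,
\begin{gather}
\Theta(x,r)+\int_{B_R(x)\setminus B_r(x)}\frac{e^\sigma|\partial_\rho U|^2}\rho\le\Theta(x,R)+C\sqrt R\qquad(0<r<R\le1),\label{mono}\\
\Theta(x,r)\le\eps_0,\quad r\le r_0\qquad\Longrightarrow\qquad r\int_{B_{r/8}(x)}|\nabla^2U|^2\le C.\label{epsreg}
\end{gather}

A \emph{test sequence} is a sequence as in Lemma~\ref{ground}, consisting of admissible maps with $\|\tau(U_j)\|\le1$. A \emph{blow-up} of it is obtained by rescaling balls $B_{r_j}(x_j)$, with $r_j\to0$, to unit size, and subtracting from $h_j$ its mean on $B_{r_j}(x_j)$. A \emph{hedgehog with centre $y_0\in\R^3$} is a map $y\mapsto(Q(y-y_0)/|y-y_0|,\text{const})$. Estimates \eqref{mono}, \eqref{epsreg} and the next lemma are proved in the Appendix.

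\begin{lemma}\label{blow}
Every blow-up has a subsequence converging strongly in $H^1_{\rm loc}(\R^3)$, and in $W^{1,4}_{\rm loc}$ off the singular set of the limit. The limit is either smooth or a hedgehog. If it is non-constant and the subtracted means are bounded, it is a hedgehog.
\end{lemma}

In cylindrical coordinates, let $Z_s=(s-2,s+2)\times\Sp^2$, with the product metric. Let $\bar h(s)$ be the mean of $h(s,\cdot)$.

\begin{lemma}\label{neck}
For every $\eta>0$ there are $\delta$ and $m_0$ with the following property. Let $U$ be as in Proposition~\ref{key}, with $\|\tau(U)\|\le1$. Then there are $a\in\Sp^3$ and $S\in[3,\infty]$ such that, in cylindrical coordinates about $a$, for all real $s$ with $|s|\le S$,
\begin{equation}\label{neckest}
\|U-(Q_s\omega,\bar h(s))\|_{W^{1,4}(Z_s)}\le\eta\quad\text{for some }Q_s\in O(3),\qquad|\bar h(s)|\le\tfrac12 .
\end{equation}
If $S<\infty$, then $|\bar h(S)|=\frac12$.
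\end{lemma}

\begin{proof}
It suffices to obtain the conclusion along a subsequence of any test sequence. Let $\ell_j$ be the infimum of the radii of the balls on which $\Theta\ge2\pi$ and the mean of $h_j$ lies in $[-1,1]$. By Lemma~\ref{ground}, $\ell_j\to0$.

Suppose that $\ell_j>0$, and blow up at such a ball of radius $\rho_j<2\ell_j$. By Lemma~\ref{blow} the limit is a hedgehog. Let $a_j$ correspond to its centre. Then $\Theta(a_j,\rho_j/4)\to4\pi$, while $\rho_j/4<\ell_j$. So the mean of $h_j$ on $B_{\rho_j/4}(a_j)$ lies outside $[-1,1]$, and the rescaled functions $h_j$ converge to $1$ or to $-1$.

If instead $\ell_j=0$, put $\rho_j=0$ and let $a_j$ be an accumulation point of such balls with radii tending to $0$. By \eqref{mono}, $\Theta(a_j,r)\ge2\pi-C\sqrt r$ for all $r\le1$.

In both cases, every blow-up about $a_j$ with radii $r_j\ge\rho_j$ subconverges to a hedgehog centred at $0$. If $r_j/\rho_j$ is bounded, this has just been shown. Otherwise the limit has positive density at $0$, by \eqref{mono}, and Lemma~\ref{blow} applies.

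At scales of order one, Lemma~\ref{ground} and \eqref{epsreg} give $U_j\to(Qu_a,0)$ in $W^{1,4}_{\rm loc}$ off $\pm a$. They also force $a_j\to\pm a$. Hence the norm in \eqref{neckest} tends to $0$, uniformly in the range $\sech s\ge\rho_j$. Let $S$ be the first $s>0$ with $|\bar h_j(s)|=\frac12$, or $S=\infty$ if there is none. Then $S\to\infty$, and $S$ lies in that range when $\rho_j>0$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Write $\tau=\tau(U)$. We may assume that $\|\tau\|\le1$, for otherwise \eqref{keyest} is trivial. Let $\eta$ be a small universal constant. Choose $\delta\le\eta$ and $m_0\ge1/\eta$ so that Lemma~\ref{neck} holds and $w_{\sigma,a}$ is $\eta$-close to $\omega$ in $C^1(\R\times\Sp^2)$.

In Steps 1--3 all derivatives refer to the product metric, including those in $\Lambda$. Put $\lambda=\sech S$ and $\varrho=e^\sigma\sech s$, and define
\[
\|y\|_S^2=\int_{-S}^S\sech s\int_{\Sp^2}\big(|\nabla y|^2+|y|^2\big).
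\]
Let $\chi(s)$ be a cut-off equal to $1$ for $|s|\le S$ and to $0$ for $|s|\ge S+1$. If $S=\infty$, we use the cut-off at a finite $S'$ and let $S'\to\infty$; the errors produced by $\chi$ are $O(\sech S')$. We shall use the Hardy inequality
\begin{equation}\label{hardy}
\int_{-S}^S\sech s\,|y(s)-y(0)|^2\,ds\le C\int_{-S}^S\sech s\,|y'|^2\,ds .
\end{equation}
By \eqref{neckest}, on each $Z_s$ with $|s|\le S$ we have $|h|\le1$, $|v-Q_s\omega|\le C\eta$ and $\|\Lambda-2\|_{L^2(Z_s)}\le C\eta$. Products of $\Lambda$ or $\Lambda-2$ with squares are estimated through the embedding $H^1\subset L^4$ on cylinders of unit length.

\smallskip\noindent\emph{Step 1: the component $h$.}
Test the equation $\dive(\varrho\nabla h)+\frac12\varrho\Lambda P'(h)=\varrho^3\tau_h$ with $\chi^2h$. We have $hP'(h)\le\eta h^2$, and the term containing $\chi'$ is at most $C\eta\lambda$. Since $\bar h(0)=0$, inequality \eqref{hardy} and the Poincar\'e inequality on $\Sp^2$ yield
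\[
\|h\|_S^2\le C\eta\big(\|h\|_S^2+\lambda\big)+C\|\tau\|\big(\|h\|_S+\sqrt\lambda\big).
\]
If $S<\infty$, then $|h|\ge\frac14$ on $Z_S$, so $\lambda\le C\|h\|_S^2$. In all cases we obtain
\begin{equation}\label{hest}
\|h\|_S+\sqrt\lambda\le C\|\tau\|.
\end{equation}

\smallskip\noindent\emph{Step 2: the energy inequality for $v$.}
Choose $Q\in O(3)$ minimizing $\int_{Z_0}|v-Qw_{\sigma,a}|^2$. After an isometry of $N$ we may assume that $Q=I$. Put $w=w_{\sigma,a}$ and $\psi=v-w$. Then
\begin{equation}\label{orth}
|\psi|\le C\eta\ \text{ on }Z_0,\qquad\int_{Z_0}\psi\cdot(e\times w)=0\quad\text{for all }e\in\R^3.
\end{equation}
The constraints $|v|^2=1-P(h)$ and $|w|=1$ give
\begin{equation}\label{constr}
v\cdot\psi=\tfrac12\big(|\psi|^2-P(h)\big),\qquad w\cdot\psi=-\tfrac12\big(|\psi|^2+P(h)\big).
\end{equation}
Subtract the equations for $v$ and $w$, and test with $\chi^2\psi$. By \eqref{constr}, the zero-order term is
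\[
(\Lambda v-|\nabla w|^2w)\cdot\psi=\tfrac12(\Lambda+|\nabla w|^2)|\psi|^2+\tfrac12(|\nabla w|^2-\Lambda)P(h).
\]
Let $|\cdot|_2$ be the $L^2(\Sp^2)$-norm for the normalized measure, and put
\[
I(\psi)=|\nabla_\omega\psi|_2^2-2|\psi|_2^2,\qquad \mathcal E=\sqrt\eta\,\|\psi\|_S^2+\|\tau\|\,\|\psi\|_S+\|\tau\|^2 .
\]
Using $P(h)\le h^2$ and \eqref{hest}, we obtain
\begin{equation}\label{vest}
\int_{-S}^S\sech s\,\big(|\partial_s\psi|_2^2+I(\psi)\big)\,ds\le C\mathcal E.
\end{equation}

\smallskip\noindent\emph{Step 3: coercivity.}
Write $\psi=\psi_0(s)+A(s)\omega+\psi_2$, where $A(s)$ is a matrix and the components of $\psi_2$ consist of spherical harmonics of degree at least $2$. Then
\[
I(\psi)=-2|\psi_0|^2+I(\psi_2),\qquad I(\psi_2)\ge4|\psi_2|_2^2,\qquad I(\psi_2)\ge\tfrac23|\nabla_\omega\psi_2|_2^2 .
\]
We claim that
\begin{equation}\label{Ilow}
I(\psi)\ge-C\sqrt\eta\,|\psi|_2^2-C|h|_2|\psi|_2\qquad\text{for a.e. }s\in(-S,S).
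\end{equation}
If $|Q_s-I|\ge\sqrt\eta$, then $|\psi|_2\ge c\sqrt\eta$ and $|\psi_0|\le C\eta$, and \eqref{Ilow} follows.

Otherwise, the identity $\psi\cdot(v+w)=-P(h)$ gives
\begin{equation}\label{normal}
|\psi\cdot\omega|\le C\sqrt\eta\,|\psi|+|h|.
\end{equation}
For a unit vector $e$, the field $(\omega\cdot e)\omega-e/3$ has components of degree $2$ and squared norm $2/9$. Pairing $\psi$ with $(\omega\cdot e)\omega$ therefore yields
\[
|\psi_0|\le\sqrt2\,|\psi_2|_2+\sqrt3\,|\psi\cdot\omega|_2 .
\]
Thus $I(\psi)\ge-C|\psi\cdot\omega|_2|\psi|_2$, and \eqref{Ilow} follows from \eqref{normal}.

By \eqref{hest}, \eqref{vest} and \eqref{Ilow}, the integrals of $\sech s\,|\partial_s\psi|_2^2$ and of $\sech s\,I(\psi)$ are both at most $C\mathcal E$. Since $\psi_0(0)=0$ by oddness, \eqref{hardy} controls $\psi_0$ and $A(s)-A(0)$. The identity $I(\psi_2)=I(\psi)+2|\psi_0|^2$ then controls $\psi_2$. Altogether,
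\[
\|\psi-A(0)\omega\|_S^2\le C\mathcal E .
\]
Inequality \eqref{normal} holds on $Z_0$, and it bounds the symmetric part of $A(0)$ by $C\sqrt{\mathcal E}$. The orthogonality in \eqref{orth} gives the same bound for the skew part. Hence $\|\psi\|_S^2\le C\mathcal E$, and for small $\eta$ this means $\|\psi\|_S\le C\|\tau\|$.

\smallskip\noindent\emph{Step 4: conclusion.}
The region $|s|>S$ lies in $B_{2\lambda}(\pm a)$. There the energies of $U$ and $w$ are at most $C\lambda\le C\|\tau\|^2$, by \eqref{mono} and Lemma~\ref{pinned}. With the Poincar\'e inequality on $\Sp^3$, this gives $\|U-(w,0)\|_{H^1}\le C\|\tau\|$.

Since $w$ is weakly harmonic, \eqref{constr} gives, in round terms,
\[
E_\sigma(U)-E_\sigma(w)=\frac12\int e^\sigma\Big(|\nabla\psi|^2+|\nabla h|^2-|\nabla w|^2\big(|\psi|^2+P(h)\big)\Big)dx .
\]
As $|\nabla w|\le C/\dist(\cdot,\pm a)$, Hardy's inequality bounds the modulus of the right-hand side by $C\|\tau\|^2$.

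Finally, let $X$ be a unit field generating left translations. By \eqref{DF}, $Xf_\sigma(a)=\frac12\int(X\sigma)e^\sigma|\nabla w|^2$. By \eqref{stat}, the same integral with $U$ in place of $w$ equals $\int\tau\cdot XU\,e^{3\sigma}$, which is $O(\|\tau\|)$. The two integrals differ by $O(\|\tau\|)$, so $|\nabla f_\sigma(a)|\le C\|\tau\|$.\qed

\section{Proofs of the main results}\label{s6}

From now on $\delta$ is as in Proposition~\ref{key}, and $m\ge\max\{m_0,4\}$ is fixed. We identify $\Sp^2$-valued maps $v$ with $(v,0)$.

\subsection{Proof of Theorem \ref{thm3}}
The map $a\mapsto\sigma^a\in C^4$ is analytic, so $f_\sigma$ is analytic. Let $\varphi_\infty=\lim_{t\to\infty}\varphi(t)$. By {\L}ojasiewicz's inequality, there is $\vartheta\in[\frac12,1)$ such that $|f_\sigma-\varphi_\infty|^\vartheta\le C|\nabla f_\sigma|$ wherever $|f_\sigma-\varphi_\infty|$ is small.

Corollary~\ref{cor} then gives $(\varphi-\varphi_\infty)^\vartheta\le CD$ for large $t$; this is trivial when $D$ is not small. As long as $\varphi>\varphi_\infty$, \eqref{edi} yields
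\[
\|\partial_tU\|\le-C\frac d{dt}(\varphi-\varphi_\infty)^{1-\vartheta}\quad\text{a.e.},
\]
and $U$ is constant after $\varphi$ reaches $\varphi_\infty$. So $U$ has finite length in $L^2$ and converges to some $U_\infty$. Along times with $D\to0$, Corollary~\ref{cor} shows that $E_\sigma(U_\infty)=\varphi_\infty$. As $E_\sigma(U(t))\le\varphi(t)$, the convergence is strong in $H^1$.\qed

\subsection{Choice of the metric}
Let $p_t$ be the heat kernel of $g_\sigma$. Let $\mu$ be the least eigenvalue of $-\Delta_{g_\sigma}$ on odd functions, and let $\phi$ be a corresponding normalized eigenfunction. On odd functions, the heat semigroup has $L^\infty$-norm at most $Ce^{-\mu t}$.

There are $t_0,c>0$ and a ball $B$ centred at $1$, of radius at most $1/10$, with the following property. Whenever $\|\sigma\|_{C^4}\le\delta$ and $|\phi(1)|\ge1/10$, we have for all $x,y\in B$
\begin{equation}\label{heat}
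\begin{aligned}
&p_t(x,y)\ge2p_t(x,-y)&&\text{for }t\le t_0,\\
&p_t(x,y)-p_t(x,-y)\ge ce^{-\mu t}&&\text{for }t\ge t_0.
\end{aligned}
\end{equation}
The first inequality follows from two-sided Gaussian bounds, and it fixes $t_0$. For $t\ge t_0$, the difference in the second line is at least $2e^{-\mu t}\phi(1)^2$ at $x=y=1$, and its gradient is $O(e^{-\mu t})$. It then suffices to shrink $B$.

\paragraph{\bf The valley.}
Embed a closed solid torus, with coordinates $\theta\in\R/2\pi\mathbb Z$ and $y\in\R^2$, $|y|\le1$, in the concentric ball $\frac14B$. Let $K=\{y=0\}$. The tube
\[
\Gamma(\xi,z)=\big(\xi\bmod2\pi,\ e^{-\xi}(3+z_1),\ e^{-\xi}z_2\big),\qquad\xi\ge2,\quad|z|\le1,
\]
is injective and spirals towards $K$. Let $W\ge0$ be smooth and compactly supported in the open unit disc, with $W(z)=1+16|z|^2$ for $|z|\le\frac34$. Let $\chi\ge0$ be smooth, equal to $0$ for $\xi\le3$ and to $1$ for $\xi\ge4$. Define
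\[
f_1(\pm\Gamma(\xi,z))=\chi(\xi)\,e^{-\xi^2}\,W(z),\qquad f_1=0\ \text{ elsewhere}.
\]
Its derivatives of order $j$ are $O(e^{2j\xi-\xi^2})$, so $f_1$ is smooth. We take $\sigma=\sigma_\eps$ from Proposition~\ref{inverse}, with $\eps>0$ small, and write $f=\eps f_1=f_\sigma-4\pi^2\ge0$.

For small $\eps$, \eqref{heat} holds. To see this, put $\sigma_1=T_{k_0}^{-1}f_1$, and recall that the Rayleigh quotient is $\int e^\sigma|\nabla\phi|^2/\int e^{3\sigma}\phi^2$. By first-order perturbation theory, any limit of $\phi$ as $\eps\to0$ has the form $\frac{\sqrt2}\pi\,e\cdot x$, where the unit vector $e$ minimizes $\int\sigma_1\big(1-10(e\cdot x)^2\big)$. By \eqref{FH}, $e$ maximizes $\int f_1(e\cdot x)^2$. As $f_1\ge0$ is supported in $\pm B$, this forces $|e\cdot1|\ge\frac12$. Hence $|\phi(1)|\ge1/10$.

\paragraph{\bf An energy barrier.}
In the sequel, constants do not depend on $\eps$. A minimizer of $E_\sigma$ among odd maps into $N$ is admissible and has zero tension. By Proposition~\ref{key}, its energy is a value of $f_\sigma$. Hence $\min E_\sigma=4\pi^2$.

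Now let $E_\sigma(U)\le4\pi^2+e$, with $e\le\delta$, and let $V$ solve \eqref{prox}. Then $\|V-U\|^2\le2e/\kappa$ and $\|\tau(V)\|^2\le2\kappa e$. Applying Proposition~\ref{key} to $V$, with a small fixed $\kappa$, we find $a'$ and $Q$ such that
\begin{equation}\label{barrier}
\|U-Qw_{\sigma,a'}\|\le C\sqrt e,\qquad f(a')\le2e.
\end{equation}

\paragraph{\bf The position of a map.}
Let $d$ be the distance between $a$ and $a'$ in $\RP$. On a ball $B_{cd}(a)$, with $c$ small, $w_{\sigma,a'}$ is almost constant, whereas $w_{\sigma,a}$ is close to $u_a$. Hence
\[
\|Qw_{\sigma,a}-Q'w_{\sigma,a'}\|\ge c'd^{3/2}.
\]
Extend the map $Qw_{\sigma,a}\mapsto a\otimes a$ to a $\frac23$-H\"older map on $L^2$, and project onto $\{a\otimes a\}\cong\RP$. On a uniform $L^2$-neighbourhood of the family, we obtain a map $\pos$ into $\RP$ with
\begin{equation}\label{holder}
\pos(Qw_{\sigma,a})=\pm a,\qquad\dist(\pos(U),\pos(V))\le C\|U-V\|^{2/3}.
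\end{equation}
We identify $B$ with its image in $\RP$.

\subsection{Motion along the valley}
For a large $\xi_0$, put
\[
\xi_{i+1}=\xi_i+\frac1{100\,\xi_i},\qquad\beta_i=\eps e^{-\xi_i^2},\qquad
\mathcal C_i=\Gamma\big([\xi_i-\xi_i^{-1},\xi_{i+1}]\times\{|z|\le\tfrac12\}\big).
\]
Then $\xi_i\to\infty$ and $\beta_{i+1}\ge0.98\,\beta_i$. We call $\{\xi=\xi_{i+1}\}$ the \emph{front} of the cell $\mathcal C_i$. The other faces of $\mathcal C_i$ are its \emph{walls}; on them $f\ge4.9\,\beta_i$.

Since $\xi_ie^{\xi_i}\beta_i^{1/3}$ is small for large $\xi_0$, a displacement of size $C\beta_i^{1/3}$ from a point of $\mathcal C_i$ keeps $|z|\le\frac34$. It changes $f$ and $e^{-\xi^2}$ by less than one per cent.

Given a generalized solution, we write $e(t)=\varphi(t)-4\pi^2\ge0$ and $\pos(t)=\pos(U(t))$. We say that $(\mathrm H_i)$ holds at time $t$ if
\[
\pos(t)\in\mathcal C_i\cap\{\xi\le\xi_i\}\qquad\text{and}\qquad e(t)\le2\beta_i .
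\]

\begin{lemma}\label{valley}
Let $\xi_0$ be large and $\eps$ small. Let $(U,\varphi)$ be a generalized solution on $[0,T)$, for either target, which satisfies $(\mathrm H_0)$ at $t=0$. Then $\pos(t)\in\bigcup_i\mathcal C_i$ for all $t<T$. If $T=\infty$, then $U$ wanders along $K$.
\end{lemma}

\begin{proof}
By \eqref{barrier}, $\pos(t)$ is well defined, and it is continuous. Suppose that $(\mathrm H_i)$ holds at time $t_i$. For $t\ge t_i$, \eqref{barrier} and \eqref{holder} provide a point within $C\beta_i^{1/3}$ of $\pos(t)$ at which $f\le4\beta_i$. So $\pos(t)$ cannot touch the walls of $\mathcal C_i$.

If $T=\infty$, it cannot stay in $\mathcal C_i$ forever. Otherwise Corollary~\ref{cor}, applied along times with $D\to0$, would give a critical point of $f$ in $\mathcal C_i$, where $\partial_\xi f<0$.

Suppose then that $\pos$ first reaches the front at time $t_{i+1}$. We claim that $e(t_{i+1})\le2\beta_{i+1}$. If not, $e>1.96\,\beta_i$ on $[t_i,t_{i+1}]$. Let $t'<t_{i+1}$ be the last time at which $\xi=\xi_i$. We show that
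\begin{equation}\label{Dlow}
D\ge c\,\beta_ie^{\xi_i}\qquad\text{on }[t',t_{i+1}].
\end{equation}
This is clear if $D^2\ge c_1\beta_i$, for a small fixed $c_1$, because $\sqrt{\beta_i}\ge\beta_ie^{\xi_i}$. Otherwise, Corollary~\ref{cor} gives a point $a'$ within $C\beta_i^{1/3}$ of $\pos(t)$ with $f(a')\ge1.86\,\beta_i$ and $|\nabla f(a')|\le CD$. At $a'$ we must have $W\ge1.8$, that is, $|z|\ge\frac15$. Differentiating $f$ in $y$ gives $|\nabla f(a')|\ge c\beta_ie^{\xi_i}$, and \eqref{Dlow} follows.

On $[t',t_{i+1}]$ the angle $\theta$ advances by $1/(100\,\xi_i)$. By \eqref{holder}, $\|U(t_{i+1})-U(t')\|\ge c\,\xi_i^{-3/2}$. Hence \eqref{edi} and \eqref{Dlow} yield
\[
2\beta_i\ge\int_{t'}^{t_{i+1}}\|\partial_tU\|\,D\,dt\ge c\,\beta_i\,e^{\xi_i}\,\xi_i^{-3/2},
\]
which is false for large $\xi_0$. Thus $(\mathrm H_{i+1})$ holds at time $t_{i+1}$.

The sequence $\pos(t_i)$ does not converge, so the times $t_i$ cannot accumulate before $T$. This proves the first assertion.

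If $T=\infty$, then $t_i\to\infty$, $e(t)\to0$, and the limit set of $\pos(t)$ is $K$. By \eqref{barrier}, the $L^2$-limit points of $U(t)$ are maps $Qw_{\sigma,a}$ with $a\in K$, and every $a\in K$ occurs. These maps have the minimal energy $4\pi^2=\lim\varphi(t)$. Hence the convergence is strong in $H^1$.
\end{proof}

\paragraph{\bf Proof of Theorem \ref{thm2}.}
Let $a_0=\Gamma(\xi_0-1/(100\,\xi_0),0)$. This point is interior to $\mathcal C_0\cap\{\xi\le\xi_0\}$, and $f(a_0)<2\beta_0$. So $(\mathrm H_0)$ holds for all odd data in an $H^1$-neighbourhood of $w_{\sigma,a_0}$, and Lemma~\ref{valley} applies.\qed

\subsection{Proof of Theorem \ref{thm1}}

\noindent\emph{Step 1: the initial datum.}
Let $(r,\omega)$ be polar coordinates about $a_0$, and let $\lambda$ be small. We modify $w_{\sigma,a_0}$ in $B_{2\lambda}(a_0)$, and by oddness in $B_{2\lambda}(-a_0)$.

For $\lambda\le r\le2\lambda$, interpolate between $w_{\sigma,a_0}$ and $\omega$, and normalize. For $r\le\lambda$, use the map $\exp_{\mathsf p}(\vartheta(r/\lambda)\omega)$, where $\mathsf p=(0,2m)$ is the pole of $N$. Here $\vartheta$ is smooth and nondecreasing, $\vartheta(r)=r$ near $0$, and $\vartheta=\dist_N(\mathsf p,\Sp^2)$ for $r\ge\frac12$.

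The resulting smooth odd map $U_0=(v_0,h_0)$ is within $O(\sqrt\lambda)$ of $w_{\sigma,a_0}$ in $H^1$. So it satisfies $(\mathrm H_0)$ if $\lambda=\lambda(\eps)$ is small. The function $h_0$ vanishes outside $\pm B$, and on $B$ it is nonnegative and not identically zero.

Let $U$ be the smooth solution with datum $U_0$, on its maximal interval $[0,T)$. It is odd by uniqueness. By Lemma~\ref{valley}, it only remains to prove that $T=\infty$.

We use two standard facts from \cite{St,CS}. First, if gradients become unbounded, in a region where the initial data are bounded in $C^3$, then point selection and parabolic rescaling produce a non-constant solution on $\R^3\times(-\infty,0]$ with bounded gradient. Second, let $\Xi(R)$ be $R^2$ times the energy at time $t-R^2$, weighted with the backward Gaussian centred at $(x,t)$. Then
\[
\Xi(r)\le C(\Xi(R)+R)\qquad\text{for small }r\le R\le\sqrt t .
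\]
On $\R^3$, the function $\Xi$ is nondecreasing.

\smallskip\noindent\emph{Step 2: a gradient bound away from $\pm B$.}
We claim that $|\nabla U|\le C$ outside $\pm\frac12B$ for all $t<T$, with $C$ independent of small $\eps$.

If not, we obtain a non-constant rescaled limit along $\eps_j\to0$, at points $(x_j,t_j)$ with $x_j\notin\pm\frac13B$ and at scales $r_j\to0$. In particular $\Xi(r_j)\ge c>0$.

By Lemma~\ref{valley}, \eqref{barrier} and the convergence of the energies, the $H^1$-distance from $U(t)$ to the maps $Qu_a$ with $a\in\frac14B$ tends to $0$ as $\eps\to0$, uniformly in $t$. For fixed $R$, this gives $\Xi(R)\le CR^2+o(1)$ if $t_j\ge R^2$. If $t_j<R^2$, the gradient bound for $U_0$ near $x_j$ gives $\Xi(\sqrt{t_j})\le CR^2$. In both cases $\limsup\Xi(r_j)\le CR$. Since $R$ is arbitrary, this is a contradiction.

\smallskip\noindent\emph{Step 3: $h$ is positive on $B$.}
By \eqref{tension},
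\[
\partial_th=\Delta_{g_\sigma}h+qh,\qquad q=\frac{\Lambda P'(h)}{2h},\qquad 0\le q\le C|\nabla U|^2h^{2m-2},
\]
and $q$ is smooth and even. Let $\tilde q$ equal $q$ outside $\pm B$ and $0$ on $\pm B$.

Step 2 implies $|h|^5\le C\|h\|^2$ outside $\pm B$, and Proposition~\ref{key} gives $\|h\|\le C\|\partial_tU\|$. Since $2m-2\ge5$ and $h$ is bounded,
\[
\alpha:=\int_0^T\|\tilde q\|_{L^\infty}\,dt\le C\int_0^T\|\partial_tU\|^2\,dt\le C\eps .
\]
Let $\tilde p$ be the fundamental solution of $\partial_t-\Delta_{g_\sigma}-\tilde q$, and put
\[
G(x,t;y,s)=\tilde p(x,t;y,s)-\tilde p(x,t;-y,s).
\]
We show that $G>0$ for $x,y\in B$.

The maximum principle gives $p_{t-s}\le\tilde p\le e^\alpha p_{t-s}$. For $t-s\le t_0$, \eqref{heat} therefore yields $G\ge\frac14p_{t-s}(x,y)$, if $\eps$ is small. At time $t=s+t_0$, the function $G$ differs from its unperturbed counterpart by $O(\alpha)$, and both are odd in $x$. Duhamel's formula, the decay of the semigroup on odd functions and Gronwall's lemma bound the difference at later times by $C\alpha e^{-\mu(t-s)}$. Hence, by \eqref{heat}, $G\ge\frac c2e^{-\mu(t-s)}$ for $t-s\ge t_0$.

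For $x\in B$, oddness and Duhamel's formula give
\[
h(x,t)=\int_BG(x,t;y,0)\,h_0(y)+\int_0^t\!\!\int_BG(x,t;y,s)\,(qh)(y,s).
\]
On compact subintervals of $[0,T)$, this is a Volterra equation with a nonnegative kernel and a bounded coefficient $q\ge0$. By iteration, $h$ is bounded below by the first term. In particular, if $T<\infty$, there is $c_2>0$ such that $h\ge c_2$ on $B\times[T/2,T)$.

\smallskip\noindent\emph{Step 4: no blow-up in finite time.}
We use a convexity argument in the spirit of \cite{DL}. Suppose that $T<\infty$, so that the gradient is unbounded. By Step 2 and oddness, we can rescale at points of $\frac12\overline B$. We obtain a non-constant solution on $\R^3\times(-\infty,0]$ with bounded gradient and $c_2\le h\le2m$.

In this range $P'$ and $P''$ are bounded below by positive constants, so $\partial_th-\Delta h\ge c|\nabla U|^2$. Integrate this against the backward Gaussian centred at the origin. As $h$ is bounded, we get
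\[
\int_1^\infty\Xi(R)\,\frac{dR}R<\infty .
\]
Since $\Xi$ is nondecreasing, it vanishes identically, and the solution is constant. This contradiction shows that $T=\infty$.\qed

\appendix
\section{Blow-up analysis}

\paragraph{\bf Proof of \eqref{mono} and \eqref{epsreg}.}
Identity \eqref{stat} with radial fields gives
\[
\partial_r\Theta\ge\frac1r\int_{\partial B_r}e^\sigma|\partial_\rho U|^2-C\Theta-Cr^{-1/2}\|\tau\|\sqrt\Theta .
\]
By Gronwall's lemma $\Theta$ is bounded, and \eqref{mono} follows.

Under the hypothesis of \eqref{epsreg}, we have $\Theta\le3\eps_0$ on all balls contained in $B_{r/2}(x)$, so $U$ is locally $W^{2,2}$ there. Let $s(y)$ be the least radius $s$ with $s\int_{B_s(y)}|\nabla U|^4=1$. Suppose that $s(y)\ll r$ at some point of $B_{r/4}(x)$. Point selection gives $y'$ with $s(y')\ll r$ and $s\ge s(y')/2$ on $B_{2s(y')}(y')$.

After rescaling, $\int_{B_1}|\nabla U|^4=1$ and $\int_{B_2}|\nabla U|^4\le C$. Since $|\Delta_{g_\sigma}U|\le2|\nabla U|_{g_\sigma}^2+|\tau|$, elliptic estimates bound $\nabla U$ in $L^6(B_1)$. H\"older's inequality then gives $1\le C\sqrt{\eps_0}$, which is false for small $\eps_0$. Thus $s\ge cr$ on $B_{r/4}(x)$, and the same elliptic estimate proves \eqref{epsreg}.\qed

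\paragraph{\bf Proof of Lemma \ref{blow}.}
The hedgehogs $u_a$ satisfy $\Theta(x,R)\le4\pi$ for small $R$, by rearrangement. Lemma~\ref{ground} and \eqref{mono} therefore give $\limsup_j\Theta\le4\pi$ on every ball, for every blow-up. The rescaled tensions tend to $0$ in $L^2$, and the error term in \eqref{mono} disappears in the limit. Further rescalings along diagonal subsequences are again blow-ups.

\smallskip\noindent\emph{Step 1: the limit targets.}
The translated functions $P$ subconverge smoothly to $P_\infty(h)=c\,e^{\pm h}$, with $c\ge0$. Moreover, $c=0$ if the subtracted means are bounded.

Consider a harmonic map of finite energy from $\R^2$ into $\{|v|^2+P_\infty(h)=1\}$. By \eqref{tension}, $\Delta h$ has a sign. Testing with logarithmic cut-offs shows that $\Lambda P_\infty'(h)=0$ and that $h$ is constant. If $c>0$, then $\Lambda=0$ and the map is constant. If $c=0$, then $v$ extends to a harmonic map $\Sp^2\to\Sp^2$ by \cite{SaU}. So \emph{a non-constant such map has $c=0$, constant $h$, and energy at least $4\pi$}.

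\smallskip\noindent\emph{Step 2: strong convergence.}
Let $\nu$ be a weak limit of the rescaled energy measures. The ratios $\nu(B_r(y))/r$ are nondecreasing in $r$. Let $\Sigma$ be the closed set where their limit as $r\to0$ is at least $\eps_0$. Off $\Sigma$, \eqref{epsreg} gives $W^{1,4}_{\rm loc}$-convergence to a smooth harmonic map. We show that $\Sigma$ is discrete, following the bubbling argument of \textsc{Lin} \cite{Li}.

Suppose that $y_i\in\Sigma\setminus\{y_0\}$ converge to $y_0$. Put $\rho_i=|y_i-y_0|$, and assume that $(y_i-y_0)/\rho_i\to e_3$. By \eqref{mono}, the upper limits in $j$ of $\rho_i^{-1}\int|\partial_\rho U_j|^2$, taken over $B_{2\rho_i}(y_0)\setminus B_{\rho_i/2}(y_0)$, tend to $0$ as $i\to\infty$. Rescale about $y_i$ at radii $\zeta_i\rho_i$, with $\zeta_i\to0$ slowly. This gives a blow-up $V_i$ and radii $R_i\to\infty$ such that
\[
\Theta(0,1)\ge\eps_0/2,\qquad\int_{B_{R_i}}|\partial_3V_i|^2\to0 .
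\]

The points near which $V_i$ is not $W^{2,2}$ have positive density, so they form an $\mathcal H^1$-null set. By the weak $L^1$ maximal inequality, there are planes $\Pi_i=\{y_3=z_i\}$, with $z_i\to0$, which avoid this set and satisfy
\[
\sup\Big\{s^{-1}\!\int_{B_s(y)}|\partial_3V_i|^2:\ y\in\Pi_i,\ B_s(y)\subset B_{R_i}\Big\}\to0 .
\]
For $y\in\Pi_i$, let $s(y)$ be the least radius at which $\Theta(y,\cdot)=\eps_0/8$. It is locally bounded below on $\Pi_i$, and $s(0,0,z_i)\le2$. Point selection gives $y^i\in\Pi_i\cap B_{R_i/2}$ with $s_i:=s(y^i)\le2$ and $s\ge s_i/2$ on $\Pi_i\cap B_{R_is_i/10}(y^i)$.

Rescale at $(y^i,s_i)$. The $y_3$-derivatives tend to $0$ in $L^2_{\rm loc}$. By \eqref{stat} with $X=\zeta e_3$, the limit energy measure is invariant under translations in $y_3$. Its density is at most $\eps_0/8$ on the plane $\{y_3=0\}$, hence everywhere. So the convergence is strong, and the limit is a non-constant harmonic map independent of $y_3$. For such a map, $\Theta(0,R)$ tends to twice the planar energy as $R\to\infty$. That energy is therefore at most $2\pi$, contradicting Step 1.

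Thus $\Sigma$ is discrete. Since $\nu$ has no atoms, the convergence is strong in $H^1_{\rm loc}$. In particular the limit $\tilde U$ is stationary, and $\Sigma$ is its singular set.

\smallskip\noindent\emph{Step 3: singular limits.}
Let $y_0\in\Sigma$. A tangent map of $\tilde U$ at $y_0$ is again the strong limit of a blow-up. It is homogeneous, non-constant, and smooth off the origin. By Step 1, the density of $\tilde U$ at $y_0$ is at least $4\pi$.

Since $\Theta\le4\pi$ at all scales, monotonicity shows that $\tilde U$ is homogeneous about $y_0$. Hence $h$ is constant, and $v$ is the homogeneous extension of a conformal or anticonformal diffeomorphism $\mathsf m$ of $\Sp^2$. Stationarity gives $\int_{\Sp^2}\omega\,|\nabla\mathsf m|^2=0$, which forces $\mathsf m\in O(3)$, as in \cite{BCL}. So $\tilde U$ is a hedgehog.

Finally, suppose that $c=0$ and that $\tilde U$ is smooth and non-constant. A blow-down of $\tilde U$ is a homogeneous, non-constant limit of a blow-up, and hence a hedgehog. The convergence is uniform on the unit sphere. Then $v:\R^3\to\Sp^2$ is continuous and has degree $\pm1$ on some large sphere, which is impossible.\qed

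\end{document}
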